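# Exact efficiency under local differential privacy with arbitrary interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact local asymptotic minimax risk under ε-local differential privacy for every differentiable vector-valued functional of a parametric or semiparametric model. The result holds for general bowl-shaped losses, every ε, and all fully interactive protocols. For regular parametric models and for bounded means, two rounds attain the bound without knowledge of the distribution. The proof turns a single transcript of an interactive protocol into an equally good mechanism for one user.

We also obtain explicit constants on growing alphabets, again against all interactive protocols. These are the sample complexity of learning a distribution in total variation, uniformly in the alphabet size and in ε, and the sharp threshold for finding heavy hitters.

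## 1. Background

Throughout, $\mathcal X$ is a standard Borel space, $\varepsilon>0$, and $Pf=\int f\,dP$. A **release** is a random variable $Y$ drawn from a kernel $Q(\cdot|X)$ satisfying $Q(A|x)\le e^\varepsilon Q(A|x')$ for all $A,x,x'$.

In a **protocol**, $n$ users hold i.i.d. data $X_1,\dots,X_n$ and write on a blackboard that initially contains a public random seed. At each step the blackboard determines whether to stop and, if not, who speaks. The speaker draws a message, in a standard Borel space, from a kernel depending on her datum and the blackboard. Private memory adds nothing, since she can resample it given these two.

The protocol must stop almost surely on every input. The law $\mathsf K(\cdot|x)$ of its transcript $Z$ must satisfy $\mathsf K(A|x)\le e^\varepsilon\mathsf K(A|x')$ whenever $x,x'\in\mathcal X^n$ differ in one coordinate. Estimators are functions of $Z$.

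This is the *fully interactive* model. For some tasks it needs exponentially fewer users than the *sequential* model, in which each user speaks once [10, 11].

### Best previous results

- **Discrete distributions.** Ye and Barg [18] found the exact constant for $\ell_u^u$ loss with $1\le u\le2$, when the alphabet is fixed and all users apply one fixed mechanism. It is attained by subset selection [16, 19]. For $u>2$ they proved only a lower bound. Later exact results, such as [13, 14], concern non-interactive mechanisms.
- **Parametric models.** Steinberger [15] proved local asymptotic mixed normality, along subsequences, for sequential protocols. He identified and attained the optimal variance for a one-dimensional parameter. Amorino and Gloter [1] studied the resulting scalar optimization problem.
- **Semiparametric models.** Duchi and Ruan [8] characterized the local minimax risk up to constant factors. Kormos and van der Vaart [12] give asymptotically exact inference from privatized data. To my knowledge, the exact optimum over protocols was not known.
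- **Means.** Asi, Feldman and Talwar [2] proved that PrivUnit [5] is optimal on the sphere among non-interactive unbiased protocols.
- **Full interaction.** The lower bounds of Duchi and Rogers [7] and of Barnes, Chen and Özgür [3] are tight up to constant factors.
- **Heavy hitters.** The optimal error has order $\sqrt{\log k/(n\varepsilon^2)}$ for $\varepsilon\le1$ [4, 6]. I know of no previous sharp constant.

## 2. Results

### 2.1 The efficiency bound

A **loss** is a continuous symmetric function $\ell:\mathbb R^d\to[0,\infty)$ with convex sublevel sets and at most polynomial growth, such that $\ell(y)\to\sup\ell\in(0,\infty]$ as $|y|\to\infty$. Every positive power of a norm is a loss. Put
$$\rho(\Sigma)=\mathbb E\,\ell(N(0,\Sigma)).$$
This function is continuous. By Anderson's lemma it is nondecreasing in the positive semidefinite order.

We use the standard semiparametric setting [20, Ch. 25]. Let $\psi$ be an $\mathbb R^d$-valued functional on a model containing $P$. Let $T$ be a linear space of mean-zero functions in $L^2(P)$. For each $g\in T$, suppose the model contains distributions $P_{n,g}$ with
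$$\int\Big[\sqrt n\,\big(dP_{n,g}^{1/2}-dP^{1/2}\big)-\tfrac12g\,dP^{1/2}\Big]^2\to0,\qquad \sqrt n\,\big(\psi(P_{n,g})-\psi(P)\big)\to\dot\psi(g),$$
where $\dot\psi:T\to\mathbb R^d$ is linear and continuous.

Call a square-integrable $\mathbb R^d$-valued release $Y$ of $X\sim P$ **admissible** if
$$\mathbb E[Y\,g(X)]=\dot\psi(g)\qquad\text{for all }g\in T.$$
Such a release is a private version of an influence function. Define
$$R(P)=\inf\{\rho(\operatorname{Cov}_PY):Y\text{ admissible}\},$$
with $R(P)=\sup\ell$ if no release is admissible.

**Theorem 1.** With the infimum taken over all fully interactive protocols and all estimators,
$$\sup_{T_0\subset T\text{ finite}}\ \liminf_{n\to\infty}\ \inf\ \max_{g\in T_0}\ \mathbb E_{P_{n,g}}\,\ell\big(\sqrt n\,(\hat\psi-\psi(P_{n,g}))\big)=R(P).$$
The same holds with $\limsup$ in place of $\liminf$.

The procedures in Theorem 1 may depend on $P$. We remove this dependence in two settings.

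**(P) Parametric models.** Let $\theta\mapsto P_\theta$ be injective on an open subset of $\mathbb R^m$ and differentiable in quadratic mean, with nonsingular Fisher information. Suppose $\psi(\theta)$ is $C^1$, and that $\theta\mapsto P_\theta f$ is $C^1$ for bounded $f$. Let $\Theta$ be any compact set of parameters, and put $V(\theta)=R(P_\theta)$.

**(M) Means.** Let $\mathcal X\subset\mathbb R^d$ be compact. Let $\Theta$ be the set of all distributions on $\mathcal X$, with the weak topology, and let $\psi(P)$ be the mean. Call $Y$ *unbiased* if $\mathbb E[Y|x]=x$ for every $x$, and put
$$V(P)=\inf_{Y\text{ unbiased}}\rho(\operatorname{Cov}_PY).$$
We will see that $V(P)=R(P)$ when $P$ has full support. This setting includes discrete distributions and all finite families of linear queries on a finite domain.

**Theorem 2.** In both settings there are two-round protocols, with one message per user, and estimators such that
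$$\limsup_n\mathbb E_{\theta_n}\ell\big(\sqrt n\,(\hat\psi-\psi(\theta_n))\big)\le V(\theta)\qquad\text{whenever }\theta_n\to\theta\text{ in }\Theta .$$

**Corollary 3.** In setting (M), over all fully interactive protocols and estimators,
$$\lim_n\ \inf\ \sup_P\ \mathbb E_P\,\ell\big(\sqrt n\,(\hat\psi-\psi(P))\big)=\sup_P\ \inf_{Y\text{ unbiased}}\rho(\operatorname{Cov}_PY).$$
For squared Euclidean loss the supremum and infimum can be exchanged, so neither interaction nor bias improves on averaging unbiased releases. On the unit sphere, PrivUnit attains this limit.

### 2.2 Explicit constants for discrete distributions

Let $\mathcal R_u(n,k,\varepsilon)$ be the minimax value of $\mathbb E\sum_j|\hat p_j-p_j|^u$ over fully interactive protocols. Here $p$ ranges over distributions on $[k]$, $k\ge2$, and $\hat p\in\mathbb R^k$. Following [18], put $C_u=\mathbb E|N(0,1)|^u$ and
$$M=\frac{(k-1)^2}{k^2(e^\varepsilon-1)^2}\ \min_{a\in\{1,\dots,k-1\}}\frac{(ae^\varepsilon+k-a)^2}{a(k-a)}.$$
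Let $\omega=k\sqrt{M/n}$.

**Theorem 4.** Fix $u\ge1$, and let $n,k,\varepsilon$ vary in any way such that $\omega\to0$. Then
$$\mathcal R_u\ge(1-o(1))\,kC_u(M/n)^{u/2}.$$
Subset selection attains this bound if $u\le2$. It also attains it for every $u$ if $\varepsilon$ is fixed and $k\to\infty$.

In particular, the number of users needed for expected total variation error $\alpha$ is
$$(1+o(1))\,\frac{k^2M}{2\pi\alpha^2}\qquad\text{as }\alpha\to0,\text{ uniformly in }k\text{ and }\varepsilon.$$

For fixed $k$ and $\varepsilon$, Corollary 3 gives $\lim n^{u/2}\mathcal R_u$ for every $u>0$. For large $u$ the answer is qualitatively different from the case $u\le2$.

**Proposition 5.** If $\varepsilon$ is large, $k\ge2e^{\varepsilon/2}$, and $u\ge u_0(k,\varepsilon)$, then two-round protocols have a strictly smaller minimax constant than every fixed mechanism. In this range the lower bound of [18] is not tight in the model of [18].

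**Theorem 6.** Fix $\varepsilon$ and $\eta\in(0,1)$. Let $n\to\infty$ with $\log n\ll\log k\ll n$, and put
$$\lambda=\frac1{\sinh(\varepsilon/2)}\sqrt{\frac{2\log k}{n}}.$$

1. A non-interactive protocol outputs, with probability tending to one uniformly in $p$, a list of $O(1/\lambda)$ symbols containing every $j$ with $p_j\ge(1+\eta)\lambda$.
2. For any fully interactive protocol that lists $k^{o(1)}$ symbols, the worst-case probability of listing every $j$ with $p_j\ge(1-\eta)\lambda$ tends to zero.
3. The minimax value of $\mathbb E\|\hat p-p\|_\infty$ is $(1+o(1))\lambda/2$.

## 3. Two lemmas

The first lemma is the rectangle property from communication complexity, used for privacy in [3, 7]. We need a version that holds at every transcript.

**Lemma 7.** For every protocol there are a finite measure $\nu$ and jointly measurable functions $q_i(z,x)\in[1,e^\varepsilon]$ such that $\mathsf K(dz|x)=\prod_iq_i(z,x_i)\,\nu(dz)$.

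*Proof.* Fix $o\in\mathcal X$ and put $\nu_0=\mathsf K(\cdot|o,\dots,o)$. By privacy, all transcript laws are equivalent to $\nu_0$. Let $\tilde q_i(z,x)$ be a jointly measurable $\nu_0$-density of the transcript when user $i$ holds $x$ and all others hold $o$.

Fix an input $(x_1,\dots,x_n)$. Dominate each message kernel of user $i$ by the average of its versions at $o$ and at $x_i$. For inputs $y\in\prod_i\{o,x_i\}$, the transcript then has a density of the form $\prod_ig_i(z,y_i)$ with respect to one common measure. Dividing by the density at $(o,\dots,o)$ gives $d\mathsf K(\cdot|x)/d\nu_0=\prod_i\tilde q_i(\cdot,x_i)$.

Let $m_i$ be the essential infimum of the family $\{\tilde q_i(\cdot,x):x\in\mathcal X\}$. For each $x$, privacy gives $0<m_i\le\tilde q_i(\cdot,x)\le e^\varepsilon m_i$ almost everywhere. Take $q_i$ to be $\tilde q_i/m_i$ clipped to $[1,e^\varepsilon]$, and take $\nu=(\prod_im_i)\nu_0$. ∎

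Given a distribution $P$ and a transcript $z$, put $r_i=q_i(z,\cdot)/Pq_i(z,\cdot)$. Three facts follow at once.

- **(F1)** $Pr_i=1$ and $\sup r_i\le e^\varepsilon\inf r_i$. In particular, $r_i\le e^\varepsilon$.
- **(F2)** Under $P^n$, given $Z=z$, the $X_i$ are independent with laws $r_iP$.
- **(F3)** The likelihood ratio of the transcript under $P'^n$ against $P^n$ is $\prod_iP'r_i$.

**Lemma 8.**

(a) If $a:\mathcal X\to\mathbb R^d$ is measurable and $|a|\le1$, there is a finitely valued release $\mathrm{RR}(a)$ with conditional mean $a(x)$ and norm $d\coth(\varepsilon/2)$.

(b) If $Y'$ is a finitely valued release and $b$ is measurable with $|b|\le\eta<1$, there is a finitely valued release $Y''$ with
$$\mathbb E[Y''|x]=\mathbb E[Y'|x]+b(x),\qquad \mathbb E[Y''Y''^\top|x]=\frac{\mathbb E[Y'Y'^\top|x]}{1-\eta}+O_{d,\varepsilon}(\eta).$$

(c) For every square-integrable release $Y$ there are finitely valued releases with the same conditional mean and with covariance under $P$ arbitrarily close to $\operatorname{Cov}_PY$.

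*Proof.* (a) Put $c=\coth(\varepsilon/2)$. Choose $j\in[d]$ uniformly and output $\pm cd\,e_j$ with probabilities $(1\pm a_j(x)/c)/2$.

(b) Output $Y'/(1-\eta)$ with probability $1-\eta$, and $\mathrm{RR}(b/\eta)$ otherwise.

(c) Approximate $Y$ in $L^2$ by a finitely valued function $Y'$ of $Y$. By privacy, $b(x)=\mathbb E[Y-Y'|x]$ satisfies $|b(x)|\le e^\varepsilon\mathbb E|Y-Y'|$ for all $x$. Apply (b). ∎

## 4. Proof of Theorem 1

### Upper bound

We may assume that some $Y$ is admissible. By Lemma 8(c) we may take it finitely valued, and we may center it. Let every user release an independent copy, and put $\hat\psi=\psi(P)+\bar Y$.

For bounded $f$ we have $\sqrt n(P_{n,g}f-Pf)\to P(fg)$. Hence $\sqrt n\,\mathbb E_{P_{n,g}}Y\to\dot\psi(g)$. The normalized error therefore converges in law to $N(0,\operatorname{Cov}_PY)$, with all moments bounded. So the risk tends to $\rho(\operatorname{Cov}_PY)$.

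### Lower bound

Let $\mathfrak M$ be the left side in Theorem 1. We may assume $\mathfrak M<\sup\ell$. We construct an admissible $Y$ with $\rho(\operatorname{Cov}Y)\le\mathfrak M$.

For $c<\sup\ell$, put $\ell_c=\min(\ell,c)$ and define $\rho_c$ accordingly. The function $\ell_c$ equals $c$ outside a compact set. It is therefore uniformly continuous, and $\rho_c(\Sigma)\to c$ as $\operatorname{tr}\Sigma\to\infty$.

Choose a sequence $(g_j)$ dense in $T$, a sequence $(f_j)$ dense in $L^2(P)$, and numbers $c_m<\sup\ell$ increasing to $\sup\ell$. In Steps 1 and 2, unmarked expectations are under $P^n$, and all $o(1)$ terms are uniform over protocols and estimators.

**Step 1: the local likelihood.** Fix $g\in T$. Let $L_n$ be the likelihood ratio of $P_{n,g}^n$ against $P^n$, and put
$$U_n=\prod_i\big(1+g(X_i)/\sqrt n\big).$$
Both variables equal $\exp\big(n^{-1/2}\sum_i g(X_i)-Pg^2/2+o_P(1)\big)$ with probability tending to one. For $L_n$ this is local asymptotic normality [20, Lemma 25.14]. For $U_n$ it follows by Taylor expansion, since $\max_i|g(X_i)|=o_P(\sqrt n)$.

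By contiguity, $L_n$ is uniformly integrable and the singular part of $P^n_{n,g}$ has vanishing mass. Also $\mathbb EU_n=1$ and $\mathbb EU_n^2\le e^{Pg^2}$. Hence $\mathbb E|L_n-U_n|\to0$. Condition on $Z$ and use (F2). Uniformly over functions with $|F|\le1$, we get
$$\mathbb E_{P_{n,g}}F(Z)=\mathbb E[F(Z)\Lambda_g]+o(1),\qquad \Lambda_g:=\mathbb E[U_n|Z]=\prod_i\Big(1+\frac{P(r_ig)}{\sqrt n}\Big).\tag{1}$$

Now fix $m\ge2$. Put $s=(g_1,\dots,g_m)^\top$, and let $B$ be the $d\times m$ matrix with columns $\dot\psi(g_j)$. Define the following functions of the transcript:
$$v_i=P(r_is),\quad S=\frac1{\sqrt n}\sum_iv_i,\quad J=\frac1n\sum_iv_iv_i^\top,\quad \Gamma=B\big(J+\tfrac1mI\big)^{-1}B^\top .$$
By (F1), $|v_i|\le e^\varepsilon P|s|$. So, uniformly over transcripts and over $h$ in bounded subsets of $\mathbb R^m$,
$$\Lambda_{h\cdot s}=(1+o(1))\,e_h,\qquad e_h:=\exp\big(h\cdot S-\tfrac12h^\top Jh\big).\tag{2}$$

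**Step 2: choosing one transcript.** Let $\mathcal G$ be the set of transcripts satisfying $|S|\le K$ and
$$\Big|\frac1n\sum_iP(r_if_j)-Pf_j\Big|\le\frac1m\qquad(j\le m).\tag{3}$$
By (F2), $S$ is the conditional expectation of $n^{-1/2}\sum_i s(X_i)$ given $Z$. Likewise, the average in (3) is the conditional expectation of $n^{-1}\sum_if_j(X_i)$. Chebyshev's inequality gives
$$\Pr(\mathcal G^c)\le P|s|^2/K^2+o(1).$$

Let $\gamma=N(0,mI)$ and $w=\int e_h\,\gamma(dh)$. By Cauchy–Schwarz,
$$\mathbb E[1_{\mathcal G}\Lambda_{h\cdot s}]\ge1-e^{P(h\cdot s)^2/2}\Pr(\mathcal G^c)^{1/2}.$$
Integrate this over a large ball, use (2), and then choose $K$ large. For all large $n$ and all protocols we obtain
$$\mathbb E[1_{\mathcal G}w]\ge1-1/m.\tag{4}$$

The probability measure $e_h\gamma(dh)/w$ is Gaussian with covariance $(J+I/m)^{-1}$. As in Hájek's classical argument [9], Anderson's lemma gives
$$\int\ell_{c_m}(t-Bh)\,e_h\,\gamma(dh)\ge w\,\rho_{c_m}(\Gamma)\qquad\text{for all }t\in\mathbb R^d.$$

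Consider these integrands as functions of $h$, for all $t$, all protocols and all transcripts in $\mathcal G$. They are equicontinuous on compact sets and bounded by $c_me^{K|h|}$. Partitioning a large ball into small cells therefore gives a finitely supported subprobability measure $\pi$, independent of $n$ and of the protocol, such that on $\mathcal G$
$$\int\ell_{c_m}(t-Bh)\,e_h\,\pi(dh)\ge w\,\rho_{c_m}(\Gamma)-1/m.\tag{5}$$

Take $T_0=\{h\cdot s:h\in\operatorname{supp}\pi\}$. For infinitely many $n$, some protocol and estimator have maximal risk over $T_0$ at most $\mathfrak M+1/m$. Apply (1), (2) and (5) with $t=\sqrt n(\hat\psi-\psi(P))$, using the uniform continuity of $\ell_{c_m}$. For a large such $n$,
$$\mathbb E[1_{\mathcal G}\,w\,\rho_{c_m}(\Gamma)]\le\mathfrak M+3/m.$$
By (4), there is a transcript in $\mathcal G$ whose matrix $\Gamma=\Gamma_m$ satisfies
$$\rho_{c_m}(\Gamma_m)\le\frac{\mathfrak M+3/m}{1-1/m}.\tag{6}$$

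**Step 3: reading the transcript as a mechanism.** Fix that transcript. Define a law $\mu_m$ of a pair $(X,Y)$ as follows. Choose $i\in[n]$ uniformly, draw $X\sim r_iP$, and set
$$Y=B\big(J+\tfrac1mI\big)^{-1}v_i.$$
This law has four properties.

(i) Its $X$-marginal is at most $e^\varepsilon P$. By (3), $|\mathbb E_{\mu_m}f_j(X)-Pf_j|\le1/m$ for $j\le m$.

(ii) $\mathbb E_{\mu_m}YY^\top=B(J+I/m)^{-1}J(J+I/m)^{-1}B^\top\preceq\Gamma_m$.

(iii) $\mathbb E_{\mu_m}[Ys(X)^\top]=B-D$, where $D=\frac1mB(J+I/m)^{-1}$ satisfies $DD^\top\preceq\Gamma_m/m$.

(iv) If $\varphi,f,f'\ge0$ and $Pf=Pf'=1$, then
$$\mathbb E_{\mu_m}[\varphi(Y)f(X)]\le e^\varepsilon\,\mathbb E_{\mu_m}[\varphi(Y)f'(X)].$$
Indeed, $P(r_if)\le\sup r_i\le e^\varepsilon\inf r_i\le e^\varepsilon P(r_if')$.

**Step 4: the limit $m\to\infty$.** By (6), $\limsup_m\rho_c(\Gamma_m)\le\mathfrak M$ for each $c<\sup\ell$. Taking $c>\mathfrak M$ shows that $(\Gamma_m)$ is bounded.

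Give $\mathcal X$ a compatible Polish topology. By (i) and (ii), the laws $\mu_m$ are tight. Along a subsequence, $\mu_m\to\mu$ weakly and $\Gamma_m\to\Gamma_\infty$. Letting $c\uparrow\sup\ell$ gives $\rho(\Gamma_\infty)\le\mathfrak M$. The $X$-marginal of $\mu$ is at most $e^\varepsilon P$, and $\mathbb E_\mu YY^\top\preceq\Gamma_\infty$ by Fatou's lemma.

Let $\varphi$ be bounded and continuous, or let $\varphi(y)=y$. Then
$$\mathbb E_{\mu_m}[\varphi(Y)f(X)]\to\mathbb E_\mu[\varphi(Y)f(X)]\qquad\text{for all }f\in L^2(P).$$
For bounded continuous $f$, this follows from weak convergence and uniform integrability. For general $f$, approximate in $L^2(P)$ and apply Cauchy–Schwarz with (i) and (ii).

Consequently, under $\mu$ we have $X\sim P$ by (i), and $\mathbb E[Yg(X)]=\dot\psi(g)$ for all $g\in T$ by (iii). Property (iv) holds for bounded $f,f'$ and continuous compactly supported $\varphi\ge0$.

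Let $Q(\cdot|x)$ be a conditional law of $Y$ given $X=x$ under $\mu$. Taking $f,f'$ to be normalized indicators gives
$$\operatorname{ess\,sup}Q\varphi\le e^\varepsilon\operatorname{ess\,inf}Q\varphi.$$
Fix a countable uniformly dense family of these $\varphi$. Outside one $P$-null set, each $Q\varphi(x)$ in the family lies between its essential bounds. On that null set, redefine $Q(\cdot|x)$ to be $Q(\cdot|x_0)$ for a fixed $x_0$ outside it. Now $Q(\cdot|x)\le e^\varepsilon Q(\cdot|x')$ for all $x,x'$.

Thus $Y$ is an admissible release, and
$$R(P)\le\rho(\operatorname{Cov}Y)\le\rho(\Gamma_\infty)\le\mathfrak M.\qquad∎$$

## 5. Proofs of Theorem 2 and Corollary 3

As in [15], a pilot round selects the mechanism for the second round. In both settings $\Theta$ is a compact metric space and $V$ is finite.

**Lemma 9.** Let $\theta_0\in\Theta$ and $a>V(\theta_0)$. There are a neighborhood $U$ of $\theta_0$ and a non-interactive procedure with a uniformly bounded estimator, using $n-\lceil\sqrt n\rceil$ users, such that
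$$\limsup_n\sup_{\theta\in U}\mathbb E_\theta\,\ell\big(\sqrt n(\hat\psi-\psi(\theta))\big)\le a.$$

*Proof in setting (P).* Let $s$ be the score at $\theta_0$. For a bounded release $W$, the derivative of $\theta\mapsto\mathbb E_\theta W$ at $\theta_0$ is $\mathbb E[Ws^\top]$. The matrix $P_{\theta_0}(ss^\top1_{|s|\le K})$ is nonsingular for large $K$. So a linear image $W$ of $\mathrm{RR}(s1_{|s|\le K}/K)$ has $\mathbb E[Ws^\top]=I$. In particular $\psi'(\theta_0)W$ is admissible, and $\theta\mapsto\mathbb E_\theta W$ has a local $C^1$ inverse $\iota$.

Choose a finitely valued admissible $Y$ with $\rho(\operatorname{Cov}_{\theta_0}Y)<a$. Put
$$H(y)=\psi(\iota(y))-\mathbb E_{\iota(y)}Y.$$
By admissibility, the derivative of $H$ vanishes at $y_0=\mathbb E_{\theta_0}W$.

Let a fraction $\delta$ of the users release $W$, and let the others release $Y$. Set $\hat\psi=\bar Y+H(\Pi\bar W)$, where $\Pi$ is the projection onto a small closed ball around $y_0$.

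Suppose $\theta_n\to\theta$ with $\theta$ near $\theta_0$. By the delta method, the normalized error is asymptotically centered normal with covariance
$$\frac{\operatorname{Cov}_\theta Y}{1-\delta}+\frac{H'\operatorname{Cov}_\theta(W)H'^\top}{\delta},\qquad H'=H'(\mathbb E_\theta W).$$
All its moments are bounded, because $H\circ\Pi$ is Lipschitz. This covariance is continuous in $\theta$, and its second term vanishes at $\theta_0$. Choose $\delta$ small and then $U$ small.

*Proof in setting (M).* Write $P=\theta_0$. Let $\mathcal U$ be the class of finitely valued unbiased releases whose output probabilities are continuous in $x$. We first show that
$$V(P)=\inf_{Y\in\mathcal U}\rho(\operatorname{Cov}_PY).\tag{7}$$

By Lemma 8(c), we may start from a finitely valued unbiased release, with kernel $Q$. Take a finite continuous partition of unity $(\chi_l)$ on $\mathcal X$, with nonempty supports of diameter at most $\eta$. Let $Q_l$ be the average of $Q(\cdot|x)$ under $\chi_lP/P\chi_l$. If $P\chi_l=0$, use instead $Q(\cdot|x_l)$ for some $x_l$ in the support of $\chi_l$.

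The kernel $\sum_l\chi_l(x)Q_l$ is private and continuous in $x$. It has the same output law under $P$ as $Q$. Its bias is continuous and at most $\eta$ in norm. The construction in Lemma 8(b) removes the bias and preserves continuity. Letting $\eta\to0$ proves (7).

For $Y\in\mathcal U$ and $P_n\to P'$, the risk of $\bar Y$ tends to $\rho(\operatorname{Cov}_{P'}Y)$, which is continuous in $P'$. The lemma follows. ∎

In setting (M), take $T$ to be the bounded mean-zero functions and $P_{n,g}=(1+g/\sqrt n)P$. Admissibility then means that $\mathbb E[Y|X]-X$ is almost surely constant. If $P$ has full support, every $P\chi_l$ is positive, so the construction above needs only almost sure unbiasedness. Hence $V(P)=R(P)$ for such $P$.

**Proof of Theorem 2.** Apply Lemma 9 for every rational $a$, and take a countable subcover of each set $\{V<a\}$. This gives open balls $B_j$, numbers $a_j$, and procedures indexed by $j$, with two properties:

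- Procedure $j$ has asymptotic risk at most $a_j$, uniformly on the concentric ball $3B_j$.
- The upper semicontinuous functions $V_N(\theta)=\min\{a_j:j\le N,\ \theta\in B_j\}$ decrease to a limit that is at most $V$.

By compactness, $V_N$ is finite everywhere for large $N$. Fix such an $N$, and let $\varrho$ be the smallest radius of $B_1,\dots,B_N$.

Any two parameters are separated by a bounded function $f$ for which $\theta\mapsto P_\theta f$ is continuous. By compactness, finitely many such functions separate all pairs at distance at least $\varrho$ by a fixed margin. Estimate their means using $\lceil\sqrt n\rceil$ users and Lemma 8(a). By Hoeffding's inequality, the best fit $\tilde\theta$ in a fine finite net satisfies $\operatorname{dist}(\tilde\theta,\theta)<\varrho$, except with probability $O(e^{-c\sqrt n})$, uniformly in $\theta$.

Among the $j\le N$ with $\tilde\theta\in2B_j$, choose one with the least $a_j$. Run procedure $j$ on the remaining users. If the pilot succeeds, then $\theta\in3B_j$ and $a_j\le V_N(\theta)$. If it fails, the loss is at most polynomial in $n$. So the risk is at most $V_N(\theta)+o(1)$, uniformly in $\theta$.

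Now let $N=N(n)\to\infty$ slowly enough that this error term still tends to zero. If $\theta_n\to\theta$, then for every fixed $N$ the limiting risk is at most $\limsup_nV_N(\theta_n)\le V_N(\theta)$. Let $N\to\infty$. ∎

**Proof of Corollary 3.** Theorem 2 and compactness give the upper bound $\sup_PV(P)$. Theorem 1 gives the lower bound $V(P)$ for each $P$ of full support.

For any other $P$, put $P_\delta=(1-\delta)P+\delta P_1$, where $P_1$ has full support. Then $\operatorname{Cov}_{P_\delta}Y\succeq(1-\delta)\operatorname{Cov}_PY$. Since $\rho$ is continuous and tends to $\sup\ell$ at infinity, $\liminf_{\delta\to0}V(P_\delta)\ge V(P)$. This proves the formula.

For squared loss the objective is $\mathbb E_P|Y|^2-|\psi(P)|^2$. It is affine in the kernel of $Y\in\mathcal U$. It is concave and continuous in $P$, which ranges over a compact convex set. Ky Fan's minimax theorem and (7) allow the exchange.

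On the sphere, let $X$ be uniform and put
$$m_*=\sup_{1\le q\le e^\varepsilon}\frac{\mathbb E[\langle X,e_1\rangle q(X)]}{\mathbb Eq(X)}.$$
The supremum is attained at $q=1+(e^\varepsilon-1)1\{\langle x,e_1\rangle>m_*\}$, because this $q$ maximizes $\mathbb E[(\langle X,e_1\rangle-m_*)q(X)]$.

By Lemma 7 with $n=1$, every release has $|\mathbb E[X|Y]|\le m_*$. For unbiased $Y$ this gives $1=\mathbb E\langle Y,X\rangle\le m_*(\mathbb E|Y|^2)^{1/2}$. PrivUnit draws a unit vector $v$ with density proportional to $1+(e^\varepsilon-1)1\{\langle v,x\rangle>m_*\}$ and releases $v/m_*$. It is unbiased and has norm $1/m_*$. So the limit is $m_*^{-2}$, and PrivUnit attains it. ∎

## 6. Proofs of Theorem 4 and Proposition 5

When $k$ grows, we replace compactness by a one-dimensional inequality, proved in the style of Gaussian isoperimetric comparison. Let $\mathcal I=\phi\circ\Phi^{-1}$, where $\phi$ and $\Phi$ are the standard normal density and distribution function. Then $\mathcal I\,\mathcal I''=-1$. For $h\ge0$ and $\beta>0$, define
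$$\Psi(h,\beta)=\int_0^1\Big|\int_{1/2}^y\frac{d\tau}{h\,\mathcal I(\tau)+\beta}\Big|^u dy .$$
For $u\ge1$, this function is jointly convex, decreasing in each argument, and homogeneous of degree $-u$. By monotone convergence, $\Psi(1,\beta)\to C_u$ as $\beta\downarrow0$.

**Lemma 10.** Let $f$ be a positive $C^2$ probability density on $[-b,b]$ with $(\log f)''\ge-h^2$. Put $\beta=f(-b)+f(b)$. Then $\int|t-a|^uf(t)\,dt\ge\Psi(h,\beta)$ for every $a\in\mathbb R$.

*Proof.* By continuity we may assume $h>0$. Let $F$ be the distribution function and put $\mathcal I_f=f\circ F^{-1}$. Then
$$\mathcal I_f\,\mathcal I_f''=(\log f)''\circ F^{-1}\ge-h^2.$$
Suppose the maximum of $\mathcal I_f-h\mathcal I$ on $[0,1]$ exceeds $\beta$. It is then attained at an interior point where $\mathcal I_f>h\mathcal I$. At that point
$$(\mathcal I_f-h\mathcal I)''\ge-h^2/\mathcal I_f+h/\mathcal I>0,$$
which is impossible at a maximum. Hence $(F^{-1})'\ge1/(h\mathcal I+\beta)$.

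For $y>1/2$, convexity gives
$$|F^{-1}(y)-a|^u+|F^{-1}(1-y)-a|^u\ge2\Big(\frac{F^{-1}(y)-F^{-1}(1-y)}2\Big)^u.$$
Insert the derivative bound, use the symmetry of $\mathcal I$, and integrate over $y$. ∎

**Lower bound in Theorem 4.** Form the $r_i$ with respect to the uniform distribution on $[k]$. Each $r_i$ is a convex combination of vectors in $\{1,e^\varepsilon\}^k$ normalized to have mean one. Such a vector with $a$ large entries has variance
$$\frac{(e^\varepsilon-1)^2a(k-a)}{(ae^\varepsilon+k-a)^2},$$
as computed in [18]. By convexity, at every transcript,
$$\frac1k\sum_j(r_i(j)-1)^2\le\frac{(1-1/k)^2}{M}.\tag{8}$$

Let $\delta=\sqrt\omega<1$ and $b=\delta/(2k)$. Draw $\theta$ uniformly from $[-b,b]^k$ and put $p_j=1/k+\theta_j-\bar\theta$, where $\bar\theta$ is the average coordinate. Then $p_j\ge(1-\delta)/k$.

By (F3), the likelihood is proportional to $L=\prod_i\langle p,r_i\rangle$. We have $\langle p,r_i\rangle\ge1-\delta$ and $\partial_{\theta_j}\langle p,r_i\rangle=r_i(j)-1$. Therefore
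$$-\partial_{\theta_j}^2\log L\le h_j(Z)^2:=\frac{\sum_i(r_i(j)-1)^2}{(1-\delta)^2}.$$
By (8) and Cauchy–Schwarz,
$$\frac1k\sum_jh_j\le h:=\frac{1-1/k}{1-\delta}\sqrt{\frac nM}.$$

Apply Lemma 10 to the conditional density of $\theta_j$ given $Z$ and the other coordinates of $\theta$. Call its boundary term $\beta_j$. A posterior density averages to the prior density, so $\mathbb E\beta_j=1/b$. Under this conditioning, $p_j$ is affine in $\theta_j$ with slope $1-1/k$. Jensen's inequality now gives
$$\mathcal R_u\ge(1-1/k)^u\sum_j\mathbb E\,\Psi(h_j,\beta_j)\ge k(1-1/k)^u\,\Psi(h,1/b).$$
Since $1/(bh)\le4\sqrt\omega$, we obtain the nonasymptotic bound
$$\mathcal R_u\ge k(M/n)^{u/2}\,(1-\sqrt\omega)^u\,\Psi(1,4\sqrt\omega).$$

**Upper bound in Theorem 4.** Let $a$ be the minimizer in the definition of $M$, and put $t=a/k$. In subset selection, a user holding $x$ reports an $a$-subset $S\subset[k]$ with probability proportional to $e^{\varepsilon1\{x\in S\}}$. A direct calculation gives
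$$\Pr(j\in S)=\pi_j:=t+\frac{p_j-1/k}{A},\qquad A=\frac{(k-1)(ae^\varepsilon+k-a)}{a(k-a)(e^\varepsilon-1)}\ge1,$$
and $M=A^2t(1-t)$.

Let $N_j\sim\mathrm{Bin}(n,\pi_j)$ count the reports containing $j$. The estimator $\hat p_j=1/k+A(N_j/n-t)$ is unbiased. Its variance is $v(p_j)/n$, where $v(p_j)=A^2\pi_j(1-\pi_j)$ is concave in $p_j$ and $v(1/k)=M$.

For each $\eta>0$ there is $K=K(u,\eta)$ such that every binomial variable $N$ satisfies
$$\mathbb E|N-\mathbb EN|^u\le(1+\eta)C_u(\operatorname{Var}N)^{u/2}+K.$$
For large variance this follows from the central limit theorem and Bernstein's inequality. For bounded variance it follows from Bernstein's inequality alone.

Since $M\ge t(1-t)\ge1/(2k)$, we have $A^2/(nM)\le2k/n\le4\omega^2$. So the risk is at most
$$(M/n)^{u/2}\Big[(1+\eta)C_u\sum_j\big(v(p_j)/M\big)^{u/2}+kK(2\omega)^u\Big].$$

For $u\le2$, the sum is at most $k$ by concavity. If $\varepsilon$ is fixed and $k\to\infty$, then $t\to1/(e^\varepsilon+1)$. The tangent line to $v$ at $1/k$ gives
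$$v(p_j)/M\le1+\frac{|p_j-1/k|}{t(1-t)},$$
so the sum is at most $k+O(1)$ for every $u$.

Finally, take $u=1$. The minimax total variation risk is $(1+o(1))\omega/\sqrt{2\pi}$. It is nonincreasing in $n$, and $k^2M\ge1$, so the sample complexity formula follows. ∎

**Proof of Proposition 5.** Given $p$, call $j$ *heavy* if $p_j>1/10$, and *light* otherwise. Reserve nine cells, and give each heavy symbol its own. Each user hashes the light symbols independently and uniformly into eleven further cells, and publishes the hash.

Suppose first that the cell containing $x$ were observed exactly. For heavy $j$, the indicator of its cell is unbiased for $1\{x=j\}$ and has variance at most $1/4$. For light $j$, use
$$\frac{11\cdot1\{x\text{ is in the cell of }j\}-1\{x\text{ is light}\}}{10}.$$
This is unbiased for $1\{x=j\}$ and has second moment at most $p_j+1/10\le1/5$.

Now release the cell by debiased 20-ary randomized response. For $\varepsilon\ge1$, this adds at most $Ce^{-\varepsilon}$ to each variance, with $C$ an absolute constant. By Corollary 3 and Theorem 2, two rounds achieve
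$$\lim_n n^{u/2}\mathcal R_u\le C_u\,k\,(1/4+Ce^{-\varepsilon})^{u/2}.\tag{9}$$

Next fix one mechanism, with densities $q_x\in[1,e^\varepsilon]$ with respect to $\nu$, as in Lemma 7. Let $\bar q$ be their average over $x$. We have $\min(q_x,q_y)\ge1$ and $\min(q_x,q_y)\ge e^{-\varepsilon}q_xq_y$. So the average of $\min(q_x,q_y)$ over all pairs is at least
$$\max(1,e^{-\varepsilon}\bar q^{\,2})\ge e^{-\varepsilon/2}\bar q.$$
After integration against $\nu$, the pairs with $x=y$ contribute $1/k\le e^{-\varepsilon/2}/2$. Hence some $x\ne y$ satisfy $\int\min(q_x,q_y)\,d\nu\ge e^{-\varepsilon/2}/2$.

In the submodel $\tau\delta_x+(1-\tau)\delta_y$, the Fisher information of the output at $\tau=1/2$ is
$$\int\frac{2(q_x-q_y)^2}{q_x+q_y}\,d\nu=4-8\int\frac{q_xq_y}{q_x+q_y}\,d\nu\le4-2e^{-\varepsilon/2}.$$
By the classical local asymptotic minimax theorem [20, Thm. 8.11], the constant of this mechanism is at least $C_u(1/4+e^{-\varepsilon/2}/8)^{u/2}$. This exceeds the right side of (9) when $\varepsilon$ is large and then $u$ is large.

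By Theorem 4, the lower bound $kC_uM^{u/2}$ of [18] is at most the left side of (9). It is therefore not tight for fixed mechanisms. ∎

## 7. Proof of Theorem 6

Put $\kappa=\sinh^2(\varepsilon/2)=(e^\varepsilon-1)^2/(4e^\varepsilon)$. Then $n\kappa\lambda^2/2=\log k$ and $\lambda\to0$.

**Lower bounds.** If $r$ satisfies (F1) and $a=\inf r$, then $P[(r-a)(e^\varepsilon a-r)]\ge0$. This gives
$$P(r-1)^2\le(e^\varepsilon a-1)(1-a)\le\kappa.\tag{10}$$

Let $m=\lfloor1/((1-\eta)\lambda)\rfloor$. Then $m\to\infty$ and $m=k^{o(1)}$. Draw $\xi_1,\dots,\xi_m$ independently and uniformly from $[k]$. Let $P_\xi$ be their empirical distribution, and let $P_{\xi,j}$ be the empirical distribution with $\xi_j$ omitted.

Fix $\xi$ and a transcript, and form the $r_i$ with respect to $P_\xi$. Put $x_{ij}=(r_i(\xi_j)-1)/(m-1)$. Then $P_{\xi,j}r_i=1-x_{ij}$. By (F3), the likelihood ratio of the transcript under $P_\xi$ against $P_{\xi,j}$ is
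$$L_j=\prod_i(1-x_{ij})^{-1}.$$
We have $\sum_jx_{ij}=0$ and $|x_{ij}|\le e^\varepsilon/(m-1)$. By (10), $\sum_jx_{ij}^2\le m\kappa/(m-1)^2$. Expanding the logarithm gives, for large $n$,
$$\frac1m\sum_j\log L_j\le(1+o(1))\frac{n\kappa}{2m^2}\le(1-\eta)\log k.$$
So for every $\xi$ and every transcript, some $j$ has $L_j\le k^{1-\eta}$.

Let $\mathcal L(Z)$ be a list of at most $N$ symbols. When the data come from $P_{\xi,j}$, the transcript is independent of $\xi_j$. Changing measure therefore gives
$$\Pr(\xi_1,\dots,\xi_m\in\mathcal L)\le\sum_j\Pr(\xi_j\in\mathcal L,\ L_j\le k^{1-\eta})\le m\,k^{1-\eta}\,\frac Nk .$$
This tends to zero if $N=k^{o(1)}$. Each $\xi_j$ has mass at least $1/m\ge(1-\eta)\lambda$, so part 2 follows.

If $\|\hat p-P_\xi\|_\infty<1/(2m)$, then the $m$ largest coordinates of $\hat p$ include every $\xi_j$. This event therefore has vanishing probability. The risk is thus at least $(1-o(1))(1-\eta)\lambda/2$. Since $\eta$ is arbitrary, this proves the lower bound in part 3.

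**Upper bounds.** We use optimized unary encoding [17]. A user holding $x$ releases $k$ independent bits. Bit $x$ has mean $1/2$, and the other bits have mean $t=1/(e^\varepsilon+1)$. This is a release.

Let $\bar B_j$ be the average of the $j$th bits, and put $\tilde p_j=(\bar B_j-t)/(1/2-t)$. This is an unbiased average of bounded variables. If $p_j<\eta\lambda$, each summand has variance $(1+o(1))/\kappa$. By Bernstein's inequality, all such $j$ satisfy
$$|\tilde p_j-p_j|\le(1+\eta)\lambda,$$
except with probability at most $2k^{1-(1+\eta)^2+o(1)}=O(1/n)$.

There are at most $1/(\eta\lambda)\le n$ other symbols. By Hoeffding's inequality, they all satisfy
$$|\tilde p_j-p_j|=O\big(\sqrt{\log n/n}\big)=o(\lambda),$$
except with probability $O(1/n)$.

On these two events, the list $\mathcal L=\{j:\tilde p_j>(1+2\eta)\lambda\}$ contains only symbols with $p_j\ge\eta\lambda$. It contains every symbol with $p_j\ge(1+3\eta)\lambda$. Replacing $\eta$ by $\eta/3$ proves part 1.

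For part 3, set $\hat p_j=\min(\tilde p_j,1)$ for $j\in\mathcal L$, and $\hat p_j=\lambda/2$ otherwise. On the same events the error is at most $(1/2+3\eta)\lambda$. Their complement contributes $O(1/n)=o(\lambda)$ to the risk. Let $\eta\to0$. ∎
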